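# Derandomizing the Lovász Local Lemma without slack for events of bounded arity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Known general derandomizations of the Lovász Local Lemma need either bounded dependency degree or a slack in the exponent, such as $epD^{1+\varepsilon}\le 1$. We remove both restrictions when each event depends on a bounded number of variables: the local lemma condition itself suffices, for arbitrary degrees and domain sizes. For unbounded arity $k$, a multiplicative slack of $e^{O(\sqrt k)}$ suffices. We also give a deterministic local lemma for permutations.

## 1. Introduction

An *instance* consists of independent variables $v\in V$, with finite domains $\Omega_v$ and rational distributions $\mu_v$, and bad events $E_1,\dots,E_m$. Each event is given as a list of forbidden assignments to at most $k$ variables. We call $k$ the *arity*, and write $N$ for the input size and $p_i=\Pr[E_i]$.

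Two events are adjacent if they share a variable. Let $\Gamma(i)$ be the set of neighbours of $i$, let $\Gamma^+(i)=\Gamma(i)\cup\{i\}$, and let $D$ be the maximum degree. The local lemma [EL] says that a *good* assignment, one avoiding all events, exists if

$$\exists\,x\in(0,1)^m:\qquad p_i\le x_i\prod_{j\in\Gamma(i)}(1-x_j)\quad\text{for all }i. \tag{LLL}$$

This holds in particular if $ep(D+1)\le1$, where $p=\max_i p_i$.

### Previous results

Moser and Tardos [MT] gave a randomized algorithm for finding a good assignment. The main problem they left open was to derandomize it for unbounded degree (see [CGH]). To my knowledge, the best general results are the following.

* **Moser and Tardos [MT]** obtain polynomial time when $D$ is constant and (LLL) holds with constant multiplicative slack.
* **Chandrasekaran, Goyal and Haeupler [CGH]** allow unbounded $D$ but need slack in the exponent. In the symmetric case they need $ep(D+1)^{1+\varepsilon}\le1$ and take time $N^{O(1/\varepsilon)}$. For $k$-SAT this allows $D\le 2^{k/(1+\varepsilon)}/e-1$.
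* **Harris [H]** extends this to instances in which the vector $(p_i^{1-\varepsilon})$ satisfies Shearer's criterion.

With only constant multiplicative slack, these methods give the bound $N^{O(\log D)}$, even for arity 2. For permutations there are randomized algorithms [HS, HV], but Harris [H] records that no deterministic algorithm is known.

### New results

**Theorem 1.** For every fixed $k$, a deterministic polynomial-time algorithm finds a good assignment for every instance of arity $k$ that satisfies (LLL).

There is no slack, and there is no restriction on the degrees, the domains or the $x_i$. The algorithm is not given $x$.

**Theorem 2.** Let $0<\varepsilon\le1$. If the vector $((1+\varepsilon)p_i)$ satisfies Shearer's criterion, a good assignment can be found deterministically in time $N^{O(1)}(D+2)^{O(k^2/\varepsilon^2)}$.

**Theorem 3.** There is an absolute constant $C_0$ such that, if $\sum_{i:\,E_i\text{ involves }v}p_i\le e^{-C_0\sqrt k}$ for every $v$, then a good assignment can be found deterministically in time $N^{O(1)}$. The exponent does not depend on $k$.

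For $k$-SAT this raises the number of occurrences per variable handled in deterministic polynomial time from $2^{(1-\varepsilon)k}$ to $2^{k-O(\sqrt k)}$.

A *pattern* is a nonempty set $P\subseteq[n]^2$ of cells in distinct rows and columns. A permutation $\sigma$ *contains* $P$ if $\sigma(a)=b$ for all $(a,b)\in P$.

**Theorem 4.** For every fixed $k$ there is $c_k>0$ with the following property. Consider a family of patterns of size at most $k$. Suppose that, for each row and each column, the patterns meeting it satisfy $\sum_P n^{-|P|}\le c_k$. Then a permutation containing none of the patterns can be found deterministically in polynomial time.

Take the patterns to be the pairs of equal entries of an $n\times n$ array that lie in distinct rows and columns. We then find a Latin transversal whenever each symbol occurs at most $c_2n$ times. This derandomizes the Erdős–Spencer theorem [ES] up to the constant.

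**What is not proved.** Unbounded arity with constant slack, such as $k$-SAT with $D\approx2^k/e$, remains open. The exponent in Theorem 1 is $O(k^{10})$. The constant $c_2$ is far smaller than the $27/256$ achieved with randomness in [HS].

### Method

Two ideas come from the resampling-oracle analysis of Harvey and Vondrák [HV].

First, a run of a resampling algorithm is governed by stable set sequences, whose weights are summed by Shearer's polynomial. (This builds on Kolipaka and Szegedy [KS].) We treat moderately long sequences as the bad events of a *new* instance, whose variables are the random seeds of the oracles. The new instance has much more slack than the old one (Section 3).

Second, a tight instance of (LLL) automatically has slack in Shearer's criterion. The slack in [HV] shrinks with the size of the instance. After a preprocessing step, we obtain slack depending only on $k$ (Section 4).

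The main new ingredient is a rounding algorithm that solves the new instance (Section 2). Rounding a product distribution inside the local lemma region was proposed in [HSV]. Our combination of a barrier with a dimension count is inspired by discrepancy algorithms [BLV, PV].

## 2. A rounding theorem

Introduce an indeterminate $\lambda_{va}$ for each $v\in V$ and $a\in\Omega_v$. For a nonempty partial assignment $\alpha$, put $\lambda^\alpha=\prod_{(v,a)\in\alpha}\lambda_{va}$. Write $\alpha\ni v$ if $\alpha$ assigns $v$. Consider

$$f(\lambda)=\sum_\alpha c_\alpha\lambda^\alpha\quad(c_\alpha\ge0),\qquad f_v(\lambda)=\sum_{\alpha\ni v}c_\alpha\lambda^\alpha .$$

The polynomial $f$ may have exponentially many terms. We assume only that it can be evaluated at nonnegative rational points in polynomial time.

**Theorem 5.** There is an absolute constant $C$ with the following property. Let $0<\delta\le 1$, and suppose that $f_v(e^\delta\mu)\le e^{-C/\delta}$ for all $v$. Then one can deterministically find a full assignment that extends no $\alpha$ with $c_\alpha\ge1$. The time is polynomial in the input size and $1/\delta$.

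For an event $E_i$, let $P_i(\lambda)$ be the sum of $\lambda^\alpha$ over its forbidden assignments. Then $P_i(e^\delta\mu)\le e^{\delta k}p_i$. **Theorem 3 follows** by taking $f=\sum_iP_i$ and $\delta=1/\lceil\sqrt k\rceil$.

### 2.1 The algorithm

Set

$$K=7000,\qquad C=2K+3,\qquad M=\sum_v|\Omega_v|+\lceil C/\delta\rceil+1,\qquad \xi=M^{-6}.$$

In this section, "poly" denotes a quantity bounded by an absolute power of $M$.

Choose a power of two $\beta\in(\frac12e^{-C/\delta},e^{-C/\delta}]$ and add $\beta\sum_{v,a}\lambda_{va}$ to $f$. After this change, $f_v(e^\delta\mu)\le4e^{-C/\delta}$.

In a *state*, each variable is either fixed or live. For a fixed variable, $\lambda_v$ is the indicator vector of its value. A live variable has a distribution $\nu_v$ on $\Omega_v$ and a number $\theta_v>0$. Let $H_v$ be the entropy of $\nu_v$ in nats, and put

$$h_v=2-e^{-H_v}\in[1,2),\qquad \lambda_{va}=\nu_{va}\,e^{\theta_vh_v}.$$

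Define

$$s_v=-\ln f_v(\lambda)-\frac K{\theta_v},\qquad \Psi=\sum_{v\text{ live}}\frac1{s_v}.$$

We maintain the invariant that $s_v>0$ for all live $v$ and $\Psi\le M$. Initially all variables are live, with $\nu=\mu$ and $\theta_v=\delta/2$. Then $s_v\ge3/\delta-\ln4\ge1$, so $\Psi\le|V|$.

While a live variable remains, perform the first applicable move.

1. **Fix.** If $\theta_v\ge H_v$ for some $v$, fix $v$ to a most likely value of $\nu_v$.
2. **Prune.** If $0<\nu_{va}<\xi$ for some $v,a$, set $\nu_{va}=0$ and renormalize $\nu_v$.
3. **Descend.** Change $(\nu,\theta)$, keeping all supports, so that $\Psi$ falls by at least $1/\mathrm{poly}$.

Sections 2.2–2.4 show that the third move is always available. Assume this for now.

A most likely value $a$ has $\nu_{va}\ge e^{-H_v}$, so $\lambda_{va}\ge1$ when $v$ is fixed. Fixing therefore increases no coordinate of $\lambda$, and it does not increase $\Psi$.

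Pruning a value of probability $\zeta<\xi$ leaves entropy at most $H_v/(1-\zeta)$. Hence $h_v$ rises by at most $e^{-H_v}H_v\zeta/(1-\zeta)\le\zeta$. Since $\theta_v<H_v\le\ln M$, each remaining $\ln\lambda_{va}$ rises by at most $(2+\theta_v)\zeta\le M^{-5}$. So each $s_u$ falls by at most $M^{-5}$. As $s_u\ge1/M$, the potential rises by at most $2M^{-2}$.

There are at most $M$ prunings, so together they add less than 1 to $\Psi$. Thus the invariant holds, and the algorithm stops after poly moves.

Suppose the output extends some $\alpha$ with $c_\alpha\ge1$. Let $v$ be the last variable of $\alpha$ to be fixed. Just before that move, $f_v(\lambda)\ge c_\alpha\lambda^\alpha\ge1$, which contradicts $s_v>0$. So the output is correct.

### 2.2 A linear algebra lemma

Write $\|\cdot\|_F$ for the Frobenius norm and $\|\cdot\|_*$ for the nuclear norm.

**Lemma 6.** Let $\mathcal U,\mathcal K$ be finite-dimensional real inner product spaces, with $\dim\mathcal U=d$. Let $S:\mathcal U\to\mathcal K$ and $T:\mathcal K\to\mathcal K$ be linear. Suppose that, for some $B>0$,

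$$\|S\|_F^2\le d-B,\qquad \|T\|_*\le B/4 .$$

Then there are $u\ne0$ and $F$ with $F=Su+TF$ and $\|F\|^2\le(1-\frac B{2d})\|u\|^2$.

*Proof.* Put $g=B/d\in(0,1]$ and $\tau=1-g/2$. The solutions $(u,F)$ of $F=Su+TF$ form a space of dimension at least $d$.

If the lemma fails, every nonzero solution has $\|F\|^2>\tau\|u\|^2$. In particular, $F$ determines the solution. We can therefore choose solutions $(u_i,F_i)$, $1\le i\le d$, with the $F_i$ orthonormal. The map $U:\mathbb R^d\to\mathcal U$ given by $e_i\mapsto u_i$ has operator norm at most $\tau^{-1/2}$. Hence

$$d=\sum_i\langle F_i,Su_i\rangle+\sum_i\langle F_i,TF_i\rangle\le\sqrt d\,\|SU\|_F+\|T\|_*\le d\sqrt{\frac{1-g}\tau}+\frac{dg}4 .$$

This gives $(1-g/4)^2\tau\le1-g$. But $(1-g/4)^2\tau>(1-g/2)^2>1-g$, a contradiction. ∎

### 2.3 A descent direction exists

Consider a state in which neither Fix nor Prune applies. From now on, $v$ ranges over live variables and $a$ over the support of $\nu_v$. The invariant and the bound $f_v(\lambda)\ge\beta$ give

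$$M^{-1}\le s_v\le M,\qquad M^{-1}\le\theta_v<H_v\le\ln M,\qquad \nu_{va}\ge\xi. \tag{1}$$

Regard $\Psi$ as a function of $(\nu,\theta)$, where each $\nu_v$ keeps its support and has sum 1.

**Lemma 7.** Either the gradient of $\Psi$ has norm at least $1/\mathrm{poly}$, or its Hessian has an eigenvalue at most $-1/\mathrm{poly}$.

*Proof.* A direction is a pair $(u,z)$ with $\sum_a\nu_{va}u_{va}=0$ for each $v$. It describes the line $\nu_{va}(1+tu_{va})$, $\theta_v+tz_v$. Primes denote derivatives at $t=0$. Put

$$|u_v|^2=\sum_a\nu_{va}u_{va}^2,\qquad \gamma_v=\theta_ve^{-H_v}.$$

Since $\theta_v<H_v$, we have $\gamma_v\le1/e$ and $\gamma_vH_v\le4/e^2$.

**Step 1: derivatives.** We have $H_v'=-\sum_a\nu_{va}u_{va}\ln\nu_{va}$ and $H_v''=-|u_v|^2$. Therefore

$$(\ln\lambda_{va})'=u_{va}+\gamma_vH_v'+h_vz_v \tag{2}$$

and

$$\begin{aligned}(\ln\lambda_{va})''&=-u_{va}^2-\gamma_v|u_v|^2-\gamma_v(H_v')^2+2z_ve^{-H_v}H_v'\\&\le-u_{va}^2-\gamma_v|u_v|^2+z_v^2/\theta_v .\end{aligned}\tag{3}$$

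The inequality follows by maximizing over $H_v'$.

Let $\mathcal A$ be the set of those $\alpha$ that contain a live variable and have weight $m_\alpha=c_\alpha\lambda^\alpha>0$. Let $\mathbb P_v$ be the distribution on $\{\alpha\ni v\}$ proportional to $m_\alpha$, with expectation $\mathbb E_v$. Writing $F(\alpha)=(\ln m_\alpha)'$, we get

$$s_v'=-\mathbb E_vF+Kz_v/\theta_v^2, \tag{4}$$

$$-s_v''=\mathbb E_v\big[(\ln m_\alpha)''+F^2\big]-(\mathbb E_vF)^2+2Kz_v^2/\theta_v^3. \tag{5}$$

Put $w_v=s_v^{-2}$, and define the measure $\pi=\sum_vw_v\mathbb P_v$ on $\mathcal A$. Let $\pi_{va}$ be the measure of $\{\alpha:(v,a)\in\alpha\}$, and let $\pi_v=\sum_a\pi_{va}$. Note that $\pi_v\ge w_v$.

Since $\Psi'=-\sum_vw_vs_v'$, equations (2) and (4) give

$$\frac{\partial\Psi}{\partial\theta_v}=\pi_vh_v-\frac{Kw_v}{\theta_v^2}.$$

The derivative of $\Psi$ along $u_v$ alone is

$$g_v(u_v)=\sum_a\pi_{va}u_{va}+\pi_v\gamma_vH_v'=\pi_v\sum_a\nu_{va}\rho_{va}u_{va},$$

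where

$$\rho_{va}=\frac{\pi_{va}}{\pi_v\nu_{va}}-1-\gamma_v(\ln\nu_{va}+H_v).$$

We have $\sum_a\nu_{va}\rho_{va}=0$, so $u_v=\rho_v$ is an admissible direction. By (1), the gradient has norm at least $1/\mathrm{poly}$ unless

$$\pi_vh_v\le\frac{3Kw_v}{2\theta_v^2}\qquad\text{and}\qquad|\rho_{va}|\le\frac{\gamma_v}2\qquad\text{for all }v,a. \tag{6}$$

So assume (6). It implies

$$\theta_v^2\le\tfrac32K,\qquad \pi_{va}\le(1+\gamma_vH_v+\gamma_v/2)\,\pi_v\nu_{va}\le2\pi_v\nu_{va}. \tag{7}$$

**Step 2: directions that preserve every $s_v$ to first order.** Let $\mathcal K=L^2(\mathcal A,\pi)$. Let $\mathcal U$ be the space of admissible $u$, with squared norm

$$Q(u)=\sum_v\Big(\sum_a\pi_{va}u_{va}^2+\gamma_v\pi_v|u_v|^2\Big).$$

Its dimension is $d=\sum_vd_v$, where $d_v=|\operatorname{supp}\nu_v|-1\ge1$. Define linear maps

$$(Su)(\alpha)=\sum_{(v,a)\in\alpha}\big(u_{va}+\gamma_vH_v'\big),\qquad TF=\sum_v\frac{h_v\theta_v^2}K(\mathbb E_vF)\,\mathbf 1_{\{\alpha\ni v\}} .$$

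Given any solution of $F=Su+TF$, set $z_v=\theta_v^2\,\mathbb E_vF/K$. By (2), this $F$ is indeed $(\ln m_\alpha)'$ in the direction $(u,z)$. By (4), every $s_v'$ vanishes. Hence $\Psi''=-\sum_vw_vs_v''$, and (3) and (5) give

$$\Psi''\le\|F\|^2-Q(u)+\sum_vz_v^2\Big(\frac{\pi_v}{\theta_v}+\frac{2Kw_v}{\theta_v^3}-\frac{K^2w_v}{\theta_v^4}\Big).$$

By (6), each bracket is at most $Kw_v\theta_v^{-4}(\frac72\theta_v-K)$. This is negative by (7). Thus

$$\Psi''\le\|F\|^2-Q(u). \tag{8}$$

**Step 3: the norm of $S$.** Let $u$ be supported on one variable $v$, and put $b=\gamma_vH_v'$. Then

$$\|Su\|^2=\sum_a\pi_{va}u_{va}^2+2b\,g_v(u_v)-\pi_vb^2\le\sum_a\pi_{va}u_{va}^2+\frac{g_v(u_v)^2}{\pi_v}.$$

By (6), the last term is at most $\frac12\gamma_v\pi_v|u_v|^2$. By (7), $Q(u)\le3\pi_v|u_v|^2$. Therefore $\|Su\|^2\le(1-\gamma_v/6)Q(u)$.

Also $e^{H_v}\le d_v+1\le2d_v$, so $d_v\gamma_v\ge\theta_v/2$. Put $\Theta=\sum_v\theta_v$. Summing over an orthonormal basis of single-variable directions gives

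$$\|S\|_F^2\le d-\Theta/12.$$

**Step 4: the norm of $T$.** The function $\mathbf 1_{\{\alpha\ni v\}}$ has norm $\sqrt{\pi_v}$, and

$$(\mathbb E_vF)^2\le\mathbb E_vF^2\le\|F\|^2/w_v. \tag{9}$$

So the $v$-th rank-one summand of $T$ has norm at most

$$\frac{h_v\theta_v^2}K\sqrt{\frac{\pi_v}{w_v}}\le\theta_v\sqrt{\frac3K}\le\frac{\theta_v}{48},$$

by (6) and $h_v\le2$. Hence $\|T\|_*\le\Theta/48$.

**Step 5: conclusion.** Apply Lemma 6 with $B=\Theta/12$. By (8), we obtain a direction with $u\neq 0$ and

$$\Psi''\le-\frac{\Theta}{24d}\,Q(u).$$

By (1), (9) and $\|F\|^2\le Q(u)$, the squared Euclidean length of this direction is at most $\mathrm{poly}\cdot Q(u)$. Finally, $\Theta/d\ge M^{-2}$. ∎

### 2.4 Implementing the descent

View $\ln f_v$ as a function of the numbers $\ln\lambda_{ua}$. Its partial derivatives of orders one to three are joint cumulants of $0/1$ random variables under $\mathbb P_v$, so they are bounded by an absolute constant.

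By (1) and the chain rule, there is a ball of radius $1/\mathrm{poly}$ around the current state on which all $s_v\ge1/(2M)$. On this ball, the first three derivatives of $\Psi$ are bounded by poly.

Lemma 7 and Taylor's theorem now give a step of length $1/\mathrm{poly}$ that lowers $\Psi$ by $1/\mathrm{poly}$. We move either against the gradient, or along a direction of negative curvature with the sign that makes the linear term nonpositive.

It suffices to know the gradient and Hessian to additive error $1/\mathrm{poly}$. Since $f$ is multi-affine, $f_v$ and each of its first and second partial derivatives can be obtained from $O(1)$ evaluations of $f$. These polynomials have nonnegative coefficients and degree at most $|V|$. A relative error $\zeta$ in $\lambda$ therefore changes them by a factor within $(1\pm\zeta)^{|V|}$, so $O(\log M)$ significant bits of $\lambda$ suffice.

A direction of negative curvature is found by symmetric Gaussian elimination on the approximate Hessian plus a small multiple of the identity. Rounding the new state to a fine enough grid, of mesh $1/\mathrm{poly}$, loses at most half of the decrease. Thus each move takes polynomial time, and Theorem 5 is proved. ∎

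## 3. Resampling amplifies slack: proof of Theorem 2

Delete all values and events of probability zero. From now on $p$ denotes the vector $(p_i)$. For $J\subseteq[m]$, put

$$q_J(p)=\sum_{I\subseteq J\text{ independent}}(-1)^{|I|}\prod_{i\in I}p_i,\qquad q=q_{[m]}.$$

*Shearer's criterion* [S] says that $q_J(p)>0$ for all $J$. Let $\mathcal S$ be the set of positive vectors that satisfy it.

A *rooted sequence* $\tau=(I_1,\dots,I_r)$ is a sequence of nonempty independent sets with $|I_1|=1$ and $I_{\ell+1}\subseteq\bigcup_{i\in I_\ell}\Gamma^+(i)$. Put $|\tau|=\sum_\ell|I_\ell|$ and $p^\tau=\prod_\ell\prod_{i\in I_\ell}p_i$.

We use three known facts. All are proved in [HV, Section 5].

* **(S1)** If $p\in\mathcal S$ and $0<\tilde p\le p$, then $\tilde p\in\mathcal S$.
* **(S2)** [KS] If $p\in\mathcal S$, then $\sum_{\tau:I_1=\{i\}}p^\tau=p_i\,q_{[m]\setminus\Gamma^+(i)}(p)/q(p)=-p_i\,\partial_i\ln q(p)$.
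* **(S3)** [BFPS] Let $Y_i(y)$ be the sum of $\prod_{j\in I}y_j$ over all independent $I\subseteq\Gamma^+(i)$. If $y>0$ and $p_i\le y_i/Y_i(y)$ for all $i$, then $p\in\mathcal S$.

Say that $\tau$ *touches* $v$ if one of its events involves $v$.

**Lemma 8.** If $a>0$ and $(1+a)p\in\mathcal S$, then for every variable $v$,

$$\sum_{\tau\text{ touches }v}\frac{p^\tau}{|\tau|}\le\ln(1+1/a).$$

*Proof.* By (S1) and (S2), $\sum_\tau t^{|\tau|-1}p^\tau=-\frac d{dt}\ln q(tp)$ for $0<t\le1$. Integrating gives $\sum_\tau p^\tau/|\tau|=-\ln q(p)$.

Let $J$ be the set of events not involving $v$. Subtracting the same identity for the subinstance $J$ shows that the sum in the lemma equals $\ln(q_J(p)/q(p))$.

The events outside $J$ form a clique. If we multiply their probabilities by $t$, then $q$ becomes an affine function of $t$. It equals $q_J(p)$ at $t=0$, and it is positive at $t=1+a$ by (S1). Hence $q(p)\ge\frac a{1+a}q_J(p)$. ∎

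Now assume $(1+\varepsilon)p\in\mathcal S$, and set

$$a=\varepsilon/8,\qquad\delta=a/k,\qquad R=\lceil(C+2)k/a^2\rceil.$$

**The new instance.** Its variables are independent *seeds* $X_{v,0},\dots,X_{v,kR}$ for each $v$, all with distribution $\mu_v$.

Let $\tau$ be a rooted sequence with $R\le|\tau|\le kR$. Consider an occurrence of $i$ in $I_\ell$ and a variable $v$ of $E_i$. This occurrence *reads* $X_{v,j}$, where $j$ is the number of occurrences involving $v$ in $I_{\ell+1},I_{\ell+2},\dots$. Let $B_\tau$ be the event that, for every occurrence, the corresponding event holds on the seeds it reads.

Distinct occurrences read disjoint sets of seeds. So the polynomial of $B_\tau$ is a product of copies of the $P_i$ in disjoint sets of variables, and $\Pr[B_\tau]=p^\tau$. Let $f$ be the sum of these polynomials over all such $\tau$.

**Theorem 5 applies to $f$.** Put $\tilde p=e^{3a}p$. Since $e^{4a}\le1+\varepsilon$, we have $(1+a)\tilde p\in\mathcal S$. Using $se^{-as}\le1/a$ and Lemma 8, we get, for every seed $(v,j)$,

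$$f_{(v,j)}(e^\delta\mu)\le\sum_{\substack{\tau\text{ touches }v\\|\tau|\ge R}}e^{-2a|\tau|}\,\tilde p^{\,\tau}\le\frac{e^{-aR}}a\ln(1+1/a)\le e^{-aR+2/a}\le e^{-C/\delta}.$$

To count the sequences, attach each element of $I_{\ell+1}$ to the least equal or adjacent element of $I_\ell$. This encodes the sequences of size $s$ with a given root as distinct rooted subtrees of the $(D+1)$-ary tree. Hence there are at most $m(e(D+1))^s$ rooted sequences of size $s$. They can be listed by adding one element at a time.

So in time $N^{O(1)}(D+2)^{O(kR)}$, Theorem 5 finds seeds for which no $B_\tau$ holds.

**These seeds make resampling stop.** This step is the witness argument of [MT, KS]. Start each variable $v$ at $X_{v,0}$. While some event holds, choose one and advance each of its variables to its next seed.

Write $s\to t$ if $s<t$ and the events resampled at steps $s$ and $t$ share a variable. Let $A_t$ consist of $t$ and all steps with a directed path to $t$.

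Suppose that $t$ is the first step with $|A_t|\ge R$. Before it, each variable was resampled fewer than $R$ times, so the seeds have not run out. The set $A_t\setminus\{t\}$ is a union of at most $k$ earlier sets $A_s$, one for the last resampling of each variable of the current event. Hence $|A_t|\le1+k(R-1)\le kR$.

Put the event of step $s\in A_t$ into $I_\ell$ if the longest path from $s$ to $t$ has $\ell$ vertices. When two steps share a variable, the earlier one gets the larger $\ell$. So this defines a rooted sequence $\tau$ of size $|A_t|$.

If a step of $A_t$ involves $v$, then all earlier steps involving $v$ also lie in $A_t$. Each occurrence therefore reads exactly the seeds that were current at its step. Thus $B_\tau$ holds, a contradiction.

It follows that $|A_t|<R$ always, so each event is resampled fewer than $R$ times. The run ends with a good assignment within $mR$ steps. ∎

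## 4. Automatic slack: proof of Theorem 1

Write $y_i=x_i/(1-x_i)$. We first remove the events whose weight $x_i$ must be close to 1.

**Lemma 9.** For fixed $k$, an instance satisfying (LLL) reduces in polynomial time, without knowledge of $x$, to an instance of arity at most $k$ that satisfies (LLL) with all $x_i\le5/6$.

*Proof.* We may assume all $p_i>0$. Among the solutions of (LLL) that are coordinatewise at most a given one, choose $x$ minimizing $\sum_ix_i$. The minimum exists by compactness, since $x_i\ge p_i$. Every inequality is then tight, as otherwise we could lower $x_i$. So

$$p_i=x_i\Pi_i,\qquad\text{where }\Pi_i=\prod_{j\in\Gamma(i)}(1-x_j).$$

We claim that

$$y_i\sum_{j\in\Gamma(i)}y_j\le1. \tag{10}$$

If not, choose $0<c<y_i$ with $c\sum_{j\in\Gamma(i)}y_j>1$. Decrease $\ln x_i$ at rate 1, and decrease $\ln x_j$ at rate $c$ for each $j\in\Gamma(i)$. The logarithm of the right side of (LLL) then changes at rate $-1+c\sum_jy_j>0$ for $i$, and at rate at least $y_i-c>0$ for each neighbour of $i$. It does not decrease for any other event. This contradicts minimality and proves (10).

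By (10), $\Pi_i\ge1-1/y_i$, and hence $p_i\ge(y_i-1)/(y_i+1)$. Call $i$ *heavy* if $p_i>2/3$. An event that is not heavy has $y_i\le5$, that is, $x_i\le5/6$.

A heavy event has $y_i>2$. By (10), no two heavy events are adjacent. A heavy event also has $\Pi_i>1/2>1/y_i$, so

$$\Pi_i(1-p_i)-(1-x_i)=(1-\Pi_i)\big(x_i\Pi_i-(1-x_i)\big)\ge0. \tag{11}$$

For each heavy $i$, merge the variables of $E_i$ into a single variable, condition it on $\overline{E_i}$, and delete $E_i$. This does not increase the arity, and the new input has size $N^{O(k)}$. A good assignment of the new instance is good for the old one.

Let $j$ be a remaining event and let $\mathcal H$ be its set of heavy neighbours. By (11), its new probability is at most

$$\frac{p_j}{\prod_{i\in \mathcal H}(1-p_i)}\le x_j\prod_{l\in\Gamma(j)\setminus \mathcal H}(1-x_l)\prod_{i\in \mathcal H}\Pi_i .$$

Every new neighbour of $j$ lies in $\Gamma(j)\setminus \mathcal H$ or in $\Gamma(i)$ for some $i\in \mathcal H$. So (LLL) still holds with the same weights. ∎

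**Lemma 10.** If an instance of arity $k$ satisfies (LLL) with all $x_i\le5/6$, then $(1+c/k^4)p\in\mathcal S$ for an absolute constant $c>0$.

*Proof.* Put

$$b=\frac1{128k},\qquad\eta=\frac1{129^2k^3},\qquad\eta'=\frac\eta{8k}.$$

Call $j$ *small* if $y_j<b$, and *large* otherwise. Let $\eta_j=\eta$ for small $j$ and $\eta_j=\eta'$ for large $j$. Put $\tilde y_j=e^{\eta_j}y_j$.

With $Z_i=\prod_{j\in\Gamma^+(i)}(1+y_j)$, condition (LLL) reads $p_i\le y_i/Z_i$. We will show that

$$Y_i(\tilde y)\le e^{0.95\eta_i}Z_i. \tag{12}$$

This gives $e^{\eta'/20}p_i\le\tilde y_i/Y_i(\tilde y)$, and (S3) and (S1) then prove the lemma.

The set $\Gamma^+(i)$ is a union of at most $k$ cliques, one for each variable of $E_i$. So its independent subsets have size at most $k$. We also have

$$\frac{1+\tilde y_j}{1+y_j}=1+x_j(e^{\eta_j}-1)\le e^{1.01x_j\eta_j}. \tag{13}$$

*Case 1: $\Gamma^+(i)$ has two disjoint subsets, each of $y$-weight at least $b$, with all edges present between them.* Include each $j\in\Gamma^+(i)$ independently with probability $x_j$. The resulting set is independent with probability $Y_i(y)/Z_i$. It meets both subsets with probability at least $(b/(1+b))^2\ge(129k)^{-2}=k\eta$. Therefore

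$$Y_i(\tilde y)\le e^{k\eta}Y_i(y)\le e^{k\eta}(1-k\eta)Z_i\le Z_i.$$

*Case 2: there is no such pair, and $i$ is large.* Considering the pair $\{i\},\Gamma(i)$ shows that $\sum_{j\in\Gamma(i)}y_j<b$. By (13) and $b\eta=\eta'/16$,

$$\ln\frac{Y_i(\tilde y)}{Z_i}\le1.01\big(\tfrac56\eta'+b\eta\big)<0.95\,\eta'.$$

*Case 3: there is no such pair, and $i$ is small.* In each of the cliques, the small events have total weight below $3b$. Otherwise they could be split into two parts of weight at least $b$. So the small events in $\Gamma^+(i)$ have total weight below $3/128$.

The large events inflate each term of $Y_i$ by a factor at most $e^{k\eta'}=e^{\eta/8}$. Applying (13) to the small events gives

$$\ln\frac{Y_i(\tilde y)}{Z_i}\le\frac\eta8+1.01\cdot\frac{3\eta}{128}<0.95\,\eta.$$

This proves (12) in all cases. ∎

Lemmas 9 and 10, followed by Theorem 2 with $\varepsilon=c/k^4$, prove Theorem 1. ∎

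## 5. Permutations: proof of Theorem 4

The resampling oracle for one entry of a permutation swaps it with a uniformly random entry [HS, HV]. We apply this swap once at every position and use Theorem 5 to choose the seeds. For $z\in[n]^n$, let

$$\sigma_z=(n\ z_n)\circ\cdots\circ(1\ z_1).$$

The variables are $z_1,\dots,z_n$, each uniform on $[n]$.

Fix a pattern $P=\{(a_1,b_1),\dots,(a_j,b_j)\}$. Put $A=\{a_1,\dots,a_j\}$ and $B=\{b_1,\dots,b_j\}$. Place token $i$ at position $a_i$. A *history* of $P$ is a sequence of steps $t=1,\dots,n$ that ends with each token $i$ at $b_i$. Each step is of one of two kinds.

* An *idle* step does nothing. It is allowed only if position $t$ holds no token.
* An *active* step specifies a value $z_t$ such that $t$ or $z_t$ holds a token, and swaps the contents of these positions.

The monomial of a history is $\prod_{t\text{ active}}\lambda_{t,z_t}$. Let $f$ be the sum of these monomials over all histories of all patterns. Dynamic programming over the token positions evaluates $f$ with $n^{O(k)}$ arithmetic operations.

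If $\sigma_z$ contains a pattern, then $z$ extends the partial assignment of one of its histories. It therefore suffices to check the hypothesis of Theorem 5 with $\delta=1$, where every $\lambda_{t,z}$ equals $e/n$.

For a history of $P$, let $W$ be the set of positions ever occupied. Let $r=|W\setminus(A\cup B)|$, and let $\ell$ be the number of active steps.

**The number of active steps.** Every active time lies in $W$, so $\ell\le|W|\le r+2k$. We claim that $\ell\ge r+j$.

A step fills at most one empty position. Charge each $c\in W\setminus A$ to a step that fills it. Do the same for each $c\in A\cap B$ that is ever vacated. If $c\in A\cap B$ is never vacated, charge it to step $c$, which is active and fills no empty position. The charged steps are distinct, so

$$\ell\ge|W\setminus A|+|A\cap B|=r+j.$$

Each history thus has weight at most $e^{r+2k}n^{-r-j}$.

**The number of histories with a given $W$.** At an active step $t$, call the token at $t$, if there is one, *pushed*. Call the token at $z_t\ne t$, if there is one, *pulled*.

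A pulled token moves to the position whose index is the current time, so it is never pushed afterwards. Hence, if a token is pushed at time $t$ and next pushed at time $t'$, then $z_t=t'$.

A history is therefore determined by the tokens pushed and pulled at each $t\in W$, together with the destination of each token's last push. There are at most $(k+1)^{2|W|}|W|^k$ possibilities.

**Summing.** For a given $r$ there are at most $n^r/r!$ choices of $W$. At most $rn^{r-1}/r!$ of them contain a prescribed $t\notin A\cup B$. Put

$$C_k=\sum_{r\ge0}\frac{r+1}{r!}\,\big(e(k+1)^2\big)^{r+2k}(r+2k)^k<\infty.$$

The histories of $P$ that are active at time $t$ have total weight at most $C_kn^{-|P|}$ if $t\in A\cup B$, and at most $C_kn^{-|P|-1}$ otherwise.

In the first case, $P$ meets row $t$ or column $t$. Summing the hypothesis over all rows also gives $\sum_Pn^{-|P|}\le c_kn$. Hence $f_t(e\mu)\le3C_kc_k$ for every $t$. Taking $c_k=e^{-C}/(3C_k)$ completes the proof. ∎
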